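# Maximal averages below the Rubio de Francia threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rubio de Francia's maximal theorem requires Fourier decay of order greater than 1/2, so it says nothing about measures of dimension at most one. We prove a sharp Nikodym maximal inequality for every doubling measure that does not concentrate near hyperplanes. Two maximal theorems follow. For every $0<s<1$, the maximal operator of a random $s$-dimensional Cantor measure on the line is almost surely bounded on $L^p$ exactly when $p>1/s$, which settles a question of Łaba and Pramanik. The sharp helical maximal theorem extends to submanifolds of any dimension, with a proof that uses no decoupling.

## 1. Introduction

For a compactly supported measure $\mu$ on $\mathbb R^d$ let
$$M_\mu f(x)=\sup_{t>0}\Big|\int f(x+ty)\,d\mu(y)\Big|,$$
and let $M_\mu^{\rm loc}$ be the same supremum over $1\le t\le2$. Estimates for these operators are understood a priori for continuous $f$.

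Rubio de Francia [R] proved that if $|\hat\mu(\xi)|\lesssim|\xi|^{-\alpha}$ with $\alpha>1/2$, then $M_\mu$ is bounded on $L^p$ for $p>1+1/(2\alpha)$. For a Salem measure of dimension $s>1$ this reads $p>1+1/s$. Ham, Kah, Lee and Li [HKLL] added endpoint and $L^p$–$L^q$ estimates and studied the effect of a Frostman condition, again for $\alpha>1/2$. Below this threshold, decay alone gives no bound (Proposition 6.1).

**Previous results below the threshold.**

* *Curves.* For nondegenerate curves in $\mathbb R^d$ the sharp range is $p>d$. This is due to Bourgain [B] for $d=2$, to [KLO, BGHS] for $d=3$, to [GMO] for $d=4$, and to Gan, Oh and Shin [GOS] in general.
* *Cantor measures.* On the line, $p\ge1/s$ is necessary for a measure of dimension $s$. Łaba and Pramanik [ŁP] obtained $p>(2-s)/s$ for $s>2/3$ and asked for the optimal range. Shmerkin and Suomala [SS] treated $s>1/2$, and reached $p>1/s$ for $s=1-\frac1{2k}$, $k\ge2$. For $s\le1/2$ the available bounds, due to Łaba [Ł], lose derivatives and concern specially constructed measures.
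* *Projections.* Cohen, Shmerkin, Wang and Zakharov [CSWZ], following Orponen and Shmerkin [OS], proved Marstrand's dimension theorem for uniformly perfect measures of directions, with analogues in higher dimensions.

We replace Fourier decay by a condition of Kleinbock, Lindenstrauss and Weiss [KLW].

**Definition.** A probability measure $\mu$ with compact support $K\subset\mathbb R^d$ is *$a$-friendly*, $0<a\le1$, if for all balls $\mathbb B$ centred on $K$, all affine functions $P\not\equiv0$ and all $\theta>0$,
$$\mu(2\mathbb B)\le C\mu(\mathbb B),\qquad \mu\{y\in \mathbb B:|P(y)|\le\theta\sup_{\mathbb B\cap K}|P|\}\le C\theta^a\mu(\mathbb B).$$

Every Ahlfors $s$-regular measure on $\mathbb R$ is $s$-friendly. Arc length on a curve of type $D$ is locally $1/D$-friendly [KM, Prop. 3.4].

Let $\chi_\delta$ be the $L^1$-normalized indicator of $\mathbb B(0,\delta)$. For $F=F_y(z)$ on $K\times\mathbb R^d$ define
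$$\mathcal N_\delta F(x)=\sup_{1\le t\le2}\int(|F_y|*\chi_\delta)(x+ty)\,d\mu(y).$$
Norms of $F$ are taken with respect to $d\mu(y)\,dz$.

**Theorem 1.** *Let $\mu$ be $a$-friendly and $p_*=1+1/a$. For all $\epsilon>0$ and $0<\delta<1$,*
$$\|\mathcal N_\delta F\|_{p_*}\le C_\epsilon\delta^{-\epsilon}\|F\|_{p_*}.$$
*Consequently $M^{\rm loc}_\mu$ maps $W^{\epsilon,p}$ to $L^p$ for all $\epsilon>0$ and $p_*\le p<\infty$.*

This applies, for instance, to the middle-third Cantor measure, which has no Fourier decay. The proof also gives a Marstrand-type theorem for projections with one-dimensional fibres, for which we claim no novelty in view of [CSWZ]. The new feature is the sharp exponent $p_*$, on which both applications depend.

**Theorem 2.** *Let $0<s<1$ and let $\mu$ be the random Ahlfors $s$-regular Cantor measure on $\mathbb R$ of [SS], recalled in §4. Almost surely:*

1. *$M_\mu$ is bounded on $L^p(\mathbb R)$ if and only if $p>1/s$.*
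2. *$M_\mu^{\rm loc}$ maps $L^p$ to $L^q$ if $p>1/s$ and $p\le q<p/(1-s)$. It does not if $p\le1/s$ or $q>p/(1-s)$.*

*If $d\ge2$ and $0<a<1$, there are $a$-friendly Ahlfors $s$-regular measures on $\mathbb R^d$, with $s$ arbitrarily close to $a$, such that $M_\mu$ is bounded on $L^p$ for $p>1+1/a$, while the Sobolev conclusion of Theorem 1 fails for $p<(1+a)/s$.*

Part 2 improves [SS] for every $s$. The last assertion shows that Theorem 1 is sharp and that Rubio de Francia's exponent continues below his threshold.

**Theorem 3.** *Let $\gamma:[0,1]^k\to\mathbb R^d$ be a smooth embedding of finite type such that $\gamma_*(du)$ is $a$-friendly. Let $\mu=\gamma_*(\psi\,du)$ with $\psi\in C_c^\infty((0,1)^k)$. Then $M_\mu$ is bounded on $L^p$ for $p>\max(2,1/a)$.*

For nondegenerate curves this is the theorem of [GOS]. For the complex curve $(z,\dots,z^D)\subset\mathbb R^{2D}$, $D\ge4$, it gives $p>D/2$, which is sharp up to the endpoint. The exponent $a$ can be smaller than the Fourier decay exponent, so Theorem 3 does not settle the general Stein–Iosevich–Sawyer conjecture for hypersurfaces.

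**Method.** We smooth each $F_y$ as much as possible without losing incidences. The ratio between a widely smoothed incidence count and the true count is then a martingale along the tree of directions, so it is nearly constant at most scales. But the true count varies in space. At most scales this confines the incidences to a hypersurface.

The smoothing step is a form of the high–low dichotomy of [GSW]. The use of martingale convergence is in the spirit of [BQ].

## 2. The main estimate

Write $X=(x,t)$ and $\pi_yX=x+ty$.

**Proposition 2.1.** *Let $\mu$ be $a$-friendly. Let $\nu$ be a measure on $[-2,2]^{d+1}$ with $\nu(\mathbb B(X,r))\le r^d$ for all $r\ge\delta$, and let $0\le F\le1$. Then*
$$\iint(F_y*\chi_\delta)(\pi_yX)\,d\nu(X)\,d\mu(y)\le C_\epsilon\delta^{-\epsilon}\|\nu\|^{1-1/p_*}\|F\|_1^{1/p_*}.$$

Fix a small $\epsilon>0$. It suffices to prove the bound with $\delta^{-C\epsilon}$. We will choose large parameters $D,R,B$, in this order, all bounded in terms of $\epsilon$. Constants $C,c$ depend only on $\mu$. Constants $C_1,c_1$ may also depend on $\epsilon,D,R$, **but not on $B$**. Constants $C_\epsilon$ may depend on all the parameters.

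### Preliminaries

By [KRS, Thm. 2.1], there are $r_0\in(0,1)$ and nested Borel partitions $\mathcal Q_m$ of $K$, with $\mathcal Q_0=\{K\}$, such that each "cube" $Q\in\mathcal Q_m$ satisfies
$$K\cap\mathbb B(y_Q,cr_0^m)\subset Q\subset\mathbb B(y_Q,Cr_0^m)$$
for some $y_Q\in K$. Friendliness gives
$$\mu\{y\in Q:|P(y)|\le\theta\sup_Q|P|\}\le C\theta^a\mu(Q).\tag{2.1}$$
In particular no cube lies in a hyperplane.

A child $Q'$ of $Q$ has $\mu(Q')\ge c\mu(Q)$, so (2.1) forces $\sup_{Q'}|P|\ge c\sup_Q|P|$. Applying this to functions $P$ that vanish at a point of $Q'$, we get
$$\operatorname{diam}Q'\ge c\operatorname{diam}Q\quad\text{in every norm.}\tag{2.2}$$

Let $\phi_T$ be the Gaussian density on $\mathbb R^d$ with covariance $T$, and put $|z|_T=|T^{-1/2}z|$. Expanding the square gives
$$|\phi_T(z+w)|\le Ce^{2|w|_T^2}\phi_{2T}(z)\qquad(z\in\mathbb R^d,\ w\in\mathbb C^d).\tag{2.3}$$

### Step 1. Maximal smoothing

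Put $I_y(T)=\int(F_y*\phi_T)(\pi_yX)\,d\nu$. Since $\chi_\delta\le C\phi_{\delta^2\rm Id}$, we must bound $\int I_y(\delta^2{\rm Id})\,d\mu$. We may assume that every $F_y$ is integrable.

We have $I_y(T)\le C\|F_y\|_1(\det T)^{-1/2}$. So we can choose $T_y\ge\delta^2\rm Id$, measurably from a countable dense set, which maximizes $I_y(T)(\det T)^\epsilon$ up to a factor 2:
$$I_y(T)\le2(\det T_y/\det T)^\epsilon I_y(T_y)\qquad(T\ge\delta^2{\rm Id}).\tag{2.4}$$

The $y$ with $\det T_y>1$ contribute at most $\min(\|\nu\|,C\delta^{-2d\epsilon}\|F\|_1)$, which is acceptable. For the remaining $y$ we have $I_y(\delta^2{\rm Id})\le2\delta^{-2d\epsilon}I_y(T_y)$, and the diameter of $K$ in the norm $|\cdot|_{T_y}$ lies in $[c,C/\delta]$.

### Step 2. Synchronizing the scales

Let $J\ge0$ be the least integer for which this diameter is at most $D^J$. For $0\le j\le J$ put $\lambda_j=D^{J-j}$. Let $m_j$ be the first generation in which the cube containing $y$ has $T_y$-diameter at most $\lambda_j$.

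The sequence $(m_j)$ is nondecreasing, lies in $[0,C\log(2/\delta)]$, and has at most $2+\log(C/\delta)/\log D$ terms. For $D$ large there are at most $C_\epsilon\delta^{-\epsilon}$ such sequences. We may therefore restrict to the set $\mathcal A$ of $y$ with one fixed sequence.

Put $g_y=F_y*\phi_{T_y}$ for $y\in\mathcal A$. This family, and the similar families below, are defined to be zero for $y\notin\mathcal A$. Let $I=\iint g_y(\pi_yX)\,d\nu\,d\mu$, and assume $I>0$. Since $\lambda_0\le CD/\delta$, it suffices to prove
$$I\le C_\epsilon\lambda_0^{C\epsilon}(\|\nu\|/I)^{1/a}\|F\|_1.\tag{2.5}$$

For $y\in K$ let $Q_j(y)$ be the cube of $\mathcal Q_{m_j}$ containing $y$. By (2.2) and the choice of $J$,
$$c\lambda_j/D\le\operatorname{diam}_{T_y}Q_j(y)\le\lambda_j\qquad(y\in\mathcal A).\tag{2.6}$$

Let $e(y')=(-y',1)$, so that $\pi_ye(y')=y-y'$. Define the symmetric convex bodies
$$V_j=\overline{\rm conv}\{\pm\lambda_j^{-1}e(y'):y'\in Q_j(y)\},\qquad U_j={\rm conv}(V_0\cup\dots\cup V_j).$$
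They depend only on $j$ and $Q_j(y)$. The body $U_0$ is comparable to a ball of radius $1/\lambda_0$, and
$$U_j\subset U_{j+1}\subset DU_j,\qquad|\pi_{y'}\xi|_{T_{y'}}\le1\quad(\xi\in U_j,\ y'\in Q_j(y)\cap\mathcal A).\tag{2.7}$$
By John's theorem, choose a linear map $L_j$, depending on the same data, with $L_j\mathbb B(0,1)\subset V_j\subset CL_j\mathbb B(0,1)$.

### Step 3. The incidence count is not locally constant

Define the probability measure
$$d\mathbb P=I^{-1}g_y(\pi_yX)\,d\nu(X)\,d\mu(y).$$
For a family $h_y$ obtained by convolving $F_y$ with a positive kernel, put
$$N_j[h](X,y)=\int_{Q_j(y)}h_{y'}(\pi_{y'}X)\,d\mu(y'),\qquad N_j=N_j[g].$$
The ratio $N_j[h]/N_j$ is the conditional expectation of $h_y(\pi_yX)/g_y(\pi_yX)$ given $(X,Q_j(y))$. So it is a martingale, with mean $I^{-1}\iint h_y(\pi_yX)\,d\nu\,d\mu$.

Let $\tilde g_y=F_y*\phi_{2T_y}$. For fixed $j$ let $g_y^+=F_y*\phi_{T_y^+}$, where
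$$T_y^+=T_y+R^2(\pi_yL_j)(\pi_yL_j)^{\top}.$$
By (2.6),
$$\det T_y^+/\det T_y\ge R^2\|T_y^{-1/2}\pi_yL_j\|^2\ge cR^2/D^2.$$
For $R$ large, (2.4) therefore gives $\mathbb E(N_j[\tilde g]/N_j)\le2$ and $\mathbb E(N_j[g^+]/N_j)\le\epsilon/2$.

Call $j$ *regular* for $(X,y)$ if
$$N_j>0,\qquad N_j[\tilde g]\le2\epsilon^{-1}N_j,\qquad N_j[g^+]\le N_j/2.$$
Each $j$ is regular with probability at least $1-2\epsilon$.

We now suppress $y$. The function $N_j$ is entire in $X$. If $j$ is regular at $X$, then (2.3) and (2.7) give
$$|N_j(X+\xi+\sqrt{-1}\,\xi')|\le C_1e^{4r^2}N_j(X)\qquad(\xi,\xi'\in rU_j).\tag{2.8}$$

Put
$$u(\zeta)=N_j(X+L_j\zeta)/N_j(X),\qquad d_k=\max_{|\beta|=k}|\partial^\beta u(0)|.$$
If $Z$ is a standard Gaussian vector, the mean of $u(RZ)$ is $N_j[g^+]/N_j$. So for regular $j$ there is a real $\zeta$ with $|\zeta|\le CR$ and $u(\zeta)\le3/4$, whereas $u(0)=1$.

By (2.8) and Cauchy's estimates, the Taylor polynomial of some degree $k_0\le C_1$ approximates $u$ within $1/8$ on this ball. Hence
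$$\max_{1\le k\le k_0}d_k\ge c_1\quad\text{for regular }j.\tag{2.9}$$

### Step 4. Choice of the step size

Take $\lceil k_0/\epsilon\rceil$ numbers $B=D^\ell$ for which the intervals $[B^{-5},B^{-\epsilon}]$ are disjoint. Take them so large that $B^{-\epsilon}<c_1$ and $C_1\log B\le B^\epsilon$ for all the constants $C_1$ below.

At most $k_0$ of these intervals contain one of $d_1,\dots,d_{k_0}$. So we can fix $B$ such that the expected number of $j<J$ with some $d_k\in[B^{-5},B^{-\epsilon}]$ is at most $\epsilon J$.

Call $j$ *good* if it is regular and none of $d_1,\dots,d_{k_0}$ lies in this interval, and *bad* otherwise. The expected number of bad $j<J$ is at most $3\epsilon J$.

Choose a residue $j_0\in[0,\ell)$, put $j_i=j_0+i\ell$, and let $n$ be the largest index with $j_n\le J$. (If $J<\ell$, take $j_0=n=0$.) For a suitable residue,
$$B^n\le\lambda_0\le B^{n+2},\qquad\mathbb E\,\#\{i<n:j_i\text{ bad}\}\le3\epsilon(n+2).\tag{2.10}$$

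### Step 5. A linear functional at each good step

Suppose $j=j_i$ is good, $i<n$. Let $k\ge1$ be least with $d_k>B^{-\epsilon}$. Let $\beta=\beta_i$ be the first multi-index, in a fixed order, with $|\beta|=k-1$ and $|\nabla\partial^\beta u(0)|>B^{-\epsilon}$. Define
$$H(X')=\partial_\zeta^\beta N_j(X'+L_j\zeta)\big|_{\zeta=0},\qquad\omega=dH(X)/N_j(X).$$
The function $H$ depends on $X$ only through $\beta$. By the minimality of $k$ and goodness,
$$|H(X)|\le B^{-5}N_j(X)\quad\text{if }\beta\ne0.\tag{2.11}$$
By (2.8) and Cauchy's estimates, $|\omega|\le C_1$ on $U_j$, and
$$|H(X+\xi)-H(X)-N_j(X)\omega(\xi)|\le C_1r^2N_j(X)\qquad(\xi\in rU_j,\ r\le1).\tag{2.12}$$

The affine function $P(y')=\lambda_j^{-1}\omega(e(y'))$ satisfies $\sup_{Q_j}|P|=\sup_{V_j}|\omega|>B^{-\epsilon}$. Put
$$\sigma_i=\sup_{Q_{j_{i+1}}(y)}|P|,\qquad\theta_i=\min(1,\max(\sigma_i,B^{-1})).$$
Since $\lambda_{j_{i+1}}=\lambda_j/B$,
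$$\sup_{U_{j_{i+1}}}|\omega|\ge B\sigma_i.\tag{2.13}$$
For bad $j_i$ put $\theta_i=1$.

Fix $X$. Then goodness and $P$ depend only on $Q=Q_{j_i}(y)$, and $\theta_i$ depends only on $Q_{j_{i+1}}(y)$. By (2.1), $\mu\{y\in Q:\theta_i\le\theta\}\le C(B^\epsilon\theta)^a\mu(Q)$. Therefore
$$\int_Q\theta_i^{-a}\,d\mu\le CB^\epsilon(\log B)\,\mu(Q)\le B^{2\epsilon}\mu(Q).$$
Integrate successively from $i=n-1$ down to $i=0$, and use $g\le1$. This gives
$$\mathbb E\prod_{i<n}\theta_i^{-a}\le B^{2\epsilon n}\|\nu\|/I.\tag{2.14}$$

### Step 6. The martingale

Let $w_y=F_y*\psi_{T_y}$, where $\psi_T(z)=(\det T)^{-1/2}\exp(-B^{-5}|z|_T)$. Then
$$\phi_T\le\psi_T\le C_\epsilon\sum_{k\ge0}2^{-k}\phi_{4^kT}.$$
By (2.7),
$$|\log N_j[w](X+\xi)-\log N_j[w](X)|\le B^{-5}\qquad(\xi\in U_j).\tag{2.15}$$

The ratios $W_i=N_{j_i}[w]/N_{j_i}$ form a martingale with $W_i\ge1$, and $\mathbb EW_i\le C_\epsilon$ by (2.4). The quotients $\rho_i=W_{i+1}/W_i$ have mean one, so
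$$\sum_{i<n}\mathbb E(\rho_i-1-\log\rho_i)=\mathbb E\log W_0-\mathbb E\log W_n\le C_\epsilon.$$
Also $|\log\rho|\le B^{-5}+C_\epsilon(\rho-1-\log\rho)$ for all $\rho>0$. Hence the integers $z_i=\lfloor B^5\log W_i\rfloor$ satisfy
$$\mathbb E\Big(z_0+\sum_{i<n}|z_{i+1}-z_i|\Big)\le2n+C_\epsilon.\tag{2.16}$$

### Step 7. Covering

Let $\mathcal G$ be the event that the random quantities in (2.10), (2.14) and (2.16) are each at most ten times the stated bound. Then $\mathbb P(\mathcal G)\ge1/2$.

The *code* of $(X,y)$ records which $j_i$ are good, the multi-indices $\beta_i$, the integers $\lfloor\log_2\theta_i\rfloor$, and the integers $z_i$. At most $C_\epsilon C^n$ sequences $(z_i)$ occur on $\mathcal G$. So the number of codes on $\mathcal G$ is at most
$$C_\epsilon(C_1\log B)^n\le C_\epsilon B^{\epsilon n}.$$

Fix $y$ with $g_y\not\equiv0$ and a code. Let $G$ be the set of $X$ such that $(X,y)\in\mathcal G$ has this code. Put $S_i=B^{-3}U_{j_i}$. Let $\kappa_i=1$ for bad $j_i$ and $\kappa_i=(B\theta_i)^{-1}$ for good $j_i$. The code determines $\kappa_i$ up to a factor 2.

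**Claim.** *The intersection $Y$ of $G$ with any translate of $S_{i+1}$ can be covered by $C_1\kappa_i|S_{i+1}|/|S_i|$ translates of $S_i$.*

*Proof.* By a maximal packing, $Y$ can be covered by $C|Y+S_i|/|S_i|$ translates of $S_i$. Fix $X\in Y$. This already proves the claim if $j=j_i$ is bad or $\sigma_i\le1/B$.

Otherwise let $X'\in Y$ and $\xi=X'-X\in2S_{i+1}\subset2B^{-2}U_j$. We show that
$$|H(X')-H(X)|\le C_1B^{-5}N_j(X).$$

* If $\beta\ne0$, apply (2.11) at both points and use (2.8).
* If $\beta=0$, then $H=N_j[w]/W_i$. Use (2.15) and the fact that $z_i$ is the same at both points.

By (2.12), $|\omega(\xi)|\le C_1B^{-4}$. Thus
$$Y+S_i\subset X+B^{-3}\{\xi\in3U_{j_{i+1}}:|\omega(\xi)|\le C_1\}.$$
Every symmetric convex body $U$ satisfies $|U\cap\{|\omega|\le h\}|\le Ch|U|/\sup_U|\omega|$. By (2.13),
$$|Y+S_i|\le C_1|S_{i+1}|/(B\sigma_i)\le C_1\kappa_i|S_{i+1}|.\qquad\square$$

Each translate of $S_0$ has $\nu$-measure at most $C_\epsilon\lambda_0^{-d}\le C_\epsilon\lambda_0|S_0|$. Iterate the claim, and use $\lambda_0\le B^{n+2}$ and the definition of $\mathcal G$. For every $X'$ we get
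$$\frac{\nu(G\cap(X'+S_n))}{|S_n|}\le C_\epsilon C_1^n\lambda_0\prod_{i<n}\kappa_i\le C_\epsilon B^{C\epsilon n}(\|\nu\|/I)^{1/a}=:\Theta.$$

By (2.3) and (2.7), $g_y(\pi_yX)\le C\tilde g_y(\pi_yX')$ whenever $X-X'\in S_n$. Also $S_n\subset\{|t|\le1\}$. Averaging over $X'=(x',t')$ gives
$$\int_Gg_y(\pi_yX)\,d\nu\le C\Theta\int_{|t'|\le3}\tilde g_y(\pi_yX')\,dX'\le C\Theta\|F_y\|_1.$$
Sum over the codes and integrate in $y$. The left side becomes $I\,\mathbb P(\mathcal G)\ge I/2$. This proves (2.5) and Proposition 2.1. ∎

## 3. Proof of Theorem 1

Linearize $\mathcal N_\delta$ by a measurable function $t(x)$. The operator is local, so we may restrict $x$ to $[0,1]^d$.

For $\Omega\subset[0,1]^d$, the lift of Lebesgue measure on $\Omega$ to the graph of $t$ satisfies $\nu(\mathbb B(X,r))\le Cr^d$. Proposition 2.1 therefore gives restricted weak type $(p_*,p_*)$ with constant $C_\epsilon\delta^{-\epsilon}$.

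Interpolation with $L^\infty$ gives the same strong bound for each $p>p_*$. Interpolating this, for $p$ close to $p_*$, with the trivial $L^1$ bound $C\delta^{-d}$ gives the bound at $p_*$.

If each $F_y$ has Fourier support in $\{|\xi|\le C/\delta\}$, then
$$|F_y|\le C\,|F_y|*\Phi_\delta*\chi_\delta,\qquad\Phi_\delta(x)=\delta^{-d}(1+|x|/\delta)^{-d-1}.$$
So for such $F$ the estimate holds without $\chi_\delta$. In particular, if $\Pi_j$ is the Littlewood–Paley projection to $|\xi|\sim2^j$, then $\|M_\mu^{\rm loc}\Pi_jf\|_p\le C_\epsilon2^{\epsilon j}\|\Pi_jf\|_p$ for $p\ge p_*$. Summing in $j$ proves the Sobolev bound. ∎

We record two further tools. Let $\mathcal T$ be the closed triangle with vertices $(0,0)$, $(1,0)$ and $(1/p_*,1/p_*)$. The bounds at the first two vertices are trivial, so interpolation gives
$$\|\mathcal N_\delta F\|_q\le C_\epsilon\delta^{-\epsilon-d(1/p-1/q)}\|F\|_p,\qquad(1/p,1/q)\in\mathcal T.\tag{3.1}$$

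The next lemma is standard. Its proof for $p<2$ is the bootstrap of [NSW].

**Lemma 3.1.** *Let $1<p<\infty$, and assume $\mu\ge0$ if $p<2$. If $\|M_\mu^{\rm loc}\Pi_j\|_{p\to p}\le C2^{-cj}$ for $j\ge1$, then $M_\mu$ is bounded on $L^p$.*

*Proof.* Let $M_k$ be the supremum over $2^{-k}\le t\le2^{1-k}$. Restrict $k$ to a finite set, and let $\Gamma<\infty$ be the norm of $\sup_kM_k$. With $M_{\rm HL}$ the Hardy–Littlewood operator,
$$\sup_kM_kf\le CM_{\rm HL}f+\sum_{j\ge1}\sup_kM_k\Pi_{k+j}f.$$

The map $(f_k)\mapsto(M_k\Pi_{k+j}f_k)$ has norm at most $C2^{-cj}$ on $L^p(\ell^p)$. With Littlewood–Paley theory this settles $p\ge2$.

By positivity, the same map has norm at most $C\Gamma$ on $L^p(\ell^\infty)$. For $p<2$ it thus has norm at most $C2^{-cjp/2}\Gamma^{1-p/2}$ on $L^p(\ell^2)$. Littlewood–Paley theory gives $\Gamma\le C+C\Gamma^{1-p/2}$, so $\Gamma\le C$. ∎

## 4. Cantor measures

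Fix an integer $b\ge2$ and digit sets $\mathcal D_n\subset(\mathbb Z/b\mathbb Z)^d$ with
$$Z_n:=|\mathcal D_1|\cdots|\mathcal D_n|\asymp b^{sn},\qquad 0<s<d.$$
Start from $[1,2]^d$. Divide each cube of generation $n-1$ into $b^d$ closed cubes, and keep those indexed by a uniformly random translate of $\mathcal D_n$. All translates are independent.

Let $\mu_n$ be normalized Lebesgue measure on generation $n$. The limit $\mu$ is Ahlfors $s$-regular. The case $d=1$, $b=2$ is the model of [SS].

As in [ŁP, SS], we estimate the differences $\sigma_n=\mu_{n+1}-\mu_n$. The new point is that a given function can correlate with only very few small pieces of $\sigma_n$.

Fix $1<p<\infty$ and a small $\eta>0$. Put $\delta=b^{-n}$, $m=\lfloor\eta n\rfloor$ and $R=b^m$. Let $Q=y_Q+[0,R\delta]^d$ be a cube of generation $n-m$. In the coordinates $y=y_Q+\delta v$, the normalized restrictions of $\mu_n$ and $\sigma_n$ to $Q$ are
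$$\mu_Q=Z^{-1}\sum_I\mathbf 1_I,\qquad\sigma_Q=Z^{-1}\sum_Ih_I.$$
Here $I$ runs over $Z\asymp R^s$ unit cubes in $[0,R]^d$, and $|h_I|\le b^d\mathbf 1_I$. Given generation $n$, the $h_I$ are independent and have expectation zero.

Let $g\ge0$ be a function on $[0,3R]^d$ with $\|g\|_p\le1$. Say that $Q$ *resonates* with $g$ if, for some $z\in[0,R]^d$ and $t\in[1,2]$,
$$\Big|\int g(z+tv)\,d\sigma_Q(v)\Big|>R^{-\eta}\int g(z+tv)\,d\mu_Q(v)+R^{2\eta-s}.\tag{4.1}$$

**Lemma 4.1.** *There is $C_0=C_0(d,p)$ such that almost surely, for all large $n$, every such $g$ resonates with at most $R^{C_0}$ cubes $Q$.*

*Proof.* Both integrals in (4.1) are linear combinations, with bounded total weight, of the numbers $\int_{I'}g(z+tv)\,dv$, where $I'$ runs over the grid cubes of side $1/b$ in $[0,R]^d$. By Hölder's inequality these numbers lie in $[0,1]$. They change by at most $C(Rh)^{1/p'}$ when $(z,t)$ moves by $h$.

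Restrict $(z,t)$ to a sufficiently fine net of $R^C$ points, and classify the functions $g$ by all these numbers to precision $R^{-d-1}$. There are at most $\exp(R^{C'})$ classes, where $C'=C'(d,p)$. Choose a representative of each. If $Q$ resonates with $g$, then the representative satisfies (4.1) at a net point with the last term halved.

Condition on generation $n$, and fix $Q$, a representative $g$ and a net point. Put $S=\int g(z+tv)\,d\mu_Q$. The integral on the left of (4.1) is a sum of independent centred terms, and the squares of their bounds sum to at most $CR^{-s}S$. Moreover
$$(R^{-\eta}S+\tfrac12R^{2\eta-s})^2\ge R^{\eta-s}S.$$
By Hoeffding's inequality, the weakened (4.1) holds at some net point with probability at most $\varpi=2R^Ce^{-cR^\eta}$. For large $n$ we have $Z_n\varpi\le e^{-1}$.

These events are independent for different $Q$. So $k$ or more of them occur with probability at most $(Z_n\varpi)^k\le e^{-k}$. Take $k=\lceil2R^{C'}\rceil$, sum over the representatives, and apply Borel–Cantelli. ∎

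**Lemma 4.2.** *Suppose every realization of $\mu$ is $a$-friendly. Let $(1/p,1/q)\in\mathcal T$, with $d/s<p<\infty$ and $s/p>d(1/p-1/q)$. Then almost surely $\|M^{\rm loc}_{\sigma_n}\|_{p\to q}\le Cb^{-cn}$ for some $c>0$.*

*Proof.* Let $\Gamma_n$ and $\Delta_n$ be the $L^p\to L^q$ norms of $M^{\rm loc}_{\mu_n}$ and $M^{\rm loc}_{\sigma_n}$. Both are finite.

Let $f\ge0$. Tile $\mathbb R^d$ by cubes $u+[0,R\delta)^d$, and put $f_u(v)=f(u+\delta v)$ on $[0,3R]^d$. Let $f^*$ equal $\|f_u\|_p$ on the tile of $u$. Then $\|f^*\|_p\le CR^{d/p}\|f\|_p$.

Let $f_Q^*$ equal $f^*$ on the tiles where $Q$ resonates with $f_u/\|f_u\|_p$, and zero elsewhere. For each $Q$, apply the definition of resonance on the tile containing $x+ty_Q$. This gives
$$\Big|\int f(x+ty)\,d\sigma_n\Big|\le R^{-\eta}\int f(x+ty)\,d\mu_n+\frac1{Z_{n-m}}\sum_Q\big(R^{2\eta-s}f^*+Cf_Q^*\big)(x+ty_Q).$$

Put $\delta'=3\sqrt d\,R\delta$. If $h\ge0$ is constant on tiles, then $h(x+ty_Q)\le C(h*\chi_{\delta'})(x+ty)$ for all $y\in Q$. Hence, with $F_y=\sum_{Q\ni y}f_Q^*$,
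$$M^{\rm loc}_{\sigma_n}f\le R^{-\eta}M^{\rm loc}_{\mu_n}f+CR^{2\eta-s}M^{\rm loc}_{\mu_n}(f^**\chi_{\delta'})+C\mathcal N_{\delta'}F.$$

Lemma 4.1 gives $\|F\|_p^p\le C(R\delta)^sR^{C_0}\|f^*\|_p^p$. By (3.1),
$$\Delta_n\le C(R^{-\eta}+R^{2\eta-s+d/p})\Gamma_n+C_\epsilon R^{C_0+2d}\,\delta^{\,s/p-d(1/p-1/q)-\epsilon}.$$
For small $\eta$ and $\epsilon$ this reads $\Delta_n\le Cb^{-cn}(\Gamma_n+1)$. Since $\Gamma_{n+1}\le\Gamma_n+\Delta_n$, the $\Gamma_n$ are bounded, and the lemma follows. ∎

### Proof of Theorem 2

We apply Lemma 4.2 to countably many exponents. Interpolation then gives the others on the same event of probability one.

**Local bounds for $d=1$.** Here $a=s$, and the edge of $\mathcal T$ opposite the origin is $1/q=s(1-1/p)$. Lemma 4.2 applies when $p>1/s$ and $q$ is slightly less than $p/(1-s)$. Smaller $q\ge p$ follow from Hölder's inequality on unit cubes. Summing over $n$ bounds $M_\mu^{\rm loc}$.

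**Local bounds for $a$-friendly $\mu$ in any dimension.** Lemma 4.2 applies for large $p=q$. Since $\mu_n\le C\mu*\chi_{C\delta}$, Theorem 1 gives $\Delta_n\le C_\epsilon b^{\epsilon n}$ at $p=q=p_*$. By interpolation, $\Delta_n$ decays geometrically for all finite $p=q>p_*$.

**Global bounds.** Fix a finite $p$ in the relevant open range. The density $\mu_n$ has variation $O(b^n)$, so
$$\|M^{\rm loc}_{\mu_n}\Pi_j\|_{\infty\to\infty}\le Cb^n2^{-j}.$$
Interpolate this with the uniform bound at an exponent slightly below $p$. Combine the result with $\|M^{\rm loc}_{\mu-\mu_n}\|_{p\to p}\le Cb^{-cn}$, and choose $b^n\approx2^{j/2}$. Lemma 3.1 now applies.

**Necessity for $d=1$.** The function $f(z)=|z|^{-s}(\log(1/|z|))^{-1}\mathbf 1_{|z|<1/2}$ lies in $L^p$ for $p\le1/s$. For $y_0\in K$, Ahlfors regularity gives $\int f(t(y-y_0))\,d\mu(y)=\infty$. So $M_\mu^{\rm loc}f=\infty$ on $[-2y_0,-y_0]$.

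The indicator of the $\delta$-neighbourhood of $K$ gives $\delta^{1/q}\lesssim\delta^{(1-s)/p}$. Hence $q\le p/(1-s)$.

**Examples for $d\ge2$.** Fix $a<s_0<1$ and a large $b$. Choose $N=\lceil b^{s_0}\rceil$ independent uniform points in $\{0,\dots,b-1\}^d$. They are distinct with high probability.

A slab of bounded width contains $k$ of them with probability at most $(CN/b)^k$, and only $b^C$ slabs need be considered. So there is a digit set $\mathcal D$ of size $N$ with at most $C_{s_0}$ points in every such slab. Its translates modulo $b$ have the same property up to a factor $2^d$.

Take $\mathcal D_n=\mathcal D$. The $b^{-n-k}$-neighbourhood of a hyperplane then meets at most $(2^dC_{s_0})^k$ of the $N^k$ descendants of a cube of generation $n$. For large $b$, every realization is therefore $a$-friendly, and its dimension $s=\log N/\log b$ is close to $s_0$.

Each $\delta$-tube has measure $O(\delta^a)$, so $K$ contains $c\delta^{-a}$ points with $\delta$-separated directions. If $f$ is a bump function on $\mathbb B(0,\delta)$, then $M_\mu^{\rm loc}f\ge c\delta^s$ on a set of measure $c\delta^{d-1-a}$. The Sobolev bound for all $\epsilon$ thus forces $p\ge(1+a)/s$. ∎

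## 5. Proof of Theorem 3

We may assume $a\le1/2$. Finite type means that for some $D\ge2$, the phase $P=\xi\cdot\gamma$ satisfies $\sum_{j=1}^D|\nabla^jP|\ge c|\xi|$.

Let $|\xi|\sim\lambda$ be large. Let $\chi$ be smooth, equal to 1 on $\mathbb B(0,1)$ and supported in $\mathbb B(0,2)$. Put
$$\rho=\Big(1+\sum_{j=2}^D|\nabla^jP(u)|^{2D!/j}\Big)^{1/(2D!)},\qquad m_u(\xi)=\chi\Big(\frac{\nabla P(u)}{\lambda^\epsilon\rho}\Big).$$

**Lemma 5.1.** $|\{u:m_u(\xi)\ne0\}|\le C_\epsilon\lambda^{-a+C\epsilon}$.

*Proof.* Let $\Phi_u(r)$ be the largest of the terms
$$\tau_j=r^j|\nabla^jP(u)|\quad(1\le j\le D),\qquad\tau_{D+1}=\lambda r^{D+1}.$$
Fix a large integer $B$. Call $i\ge0$ *pure of degree $j$* for $u$ if, at $r=B^{-i}$, the term $\tau_j$ exceeds all the others by a factor $B^{D+1}$. All but $C$ indices are pure. Their degrees are at most $D$ and do not increase with $i$.

Let $n$ be the first index with $\Phi_u(B^{-n})\le\lambda^{3\epsilon}$. If $m_u(\xi)\ne0$ and $\tau_1$ is the largest term, then $\tau_1\le C\lambda^\epsilon\max(1,\tau_1^{1/2})$, so $\tau_1\le C\lambda^{2\epsilon}$. Hence all pure $i<n$ have degree $j_i\ge2$. Comparing $\Phi_u(1)$ with $\Phi_u(B^{-n})$ gives
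$$\prod_{i<n\text{ pure}}B^{-j_i}\le B^C\lambda^{3\epsilon-1}.$$

There are at most $(\log\lambda)^C$ choices for $n$, the pure indices below $n$ and their degrees. Let $E$ be the set of $u$ with $m_u(\xi)\ne0$ and one fixed choice.

Let $i<n$ be pure of degree $j$, let $Q$ be a $B$-adic cube of side $r=B^{-i}$, and let $u,u'\in E\cap Q$. By Taylor's theorem, $\Phi:=\Phi_u(r)\asymp\Phi_{u'}(r)$. If $P_0$ is the Taylor term of degree $j$ at $u$, then on $Q$
$$|P-P(u)-P_0|+r|\nabla(P-P_0)|\le CB^{-D-1}\Phi.$$
Since $j\ge2$, purity at $u'$ gives $r|\nabla P(u')|\le CB^{-D-1}\Phi$. Euler's identity for $P_0$ now yields $|P(u')-P(u)|\le CB^{-D-1}\Phi$.

So $|P-P(u)|\le CB^{-j}\Phi$ on every child of $Q$ that meets $E$, while $\sup_Q|P-P(u)|\ge c\Phi$. By friendliness, these children occupy a fraction at most $CB^{-ja}$ of $Q$. Therefore
$$|E|\le C^n(B^C\lambda^{3\epsilon-1})^a.$$
Since $n\le C+\log\lambda/\log B$, a large $B$ proves the lemma. ∎

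Let $f$ have frequency $\sim\lambda$, and let $F_u$ be the function with Fourier transform $m_u\hat f$. Then
$$\int f(x+ty)\,d\mu(y)=\int F_u(x+t\gamma(u))\psi(u)\,du+\mathcal E_tf(x),$$
where $\mathcal E_t$ has multiplier $\int e^{itP}(1-m_u)\psi\,du$.

Decompose $m_u$ smoothly into pieces with $\rho\sim2^l$. Each piece is a uniformly smooth, compactly supported function of the quantities $\lambda^{-\epsilon}2^{-l}\nabla P$ and $2^{-lj}\nabla^jP$, which are linear in $\xi$. So each piece is the Fourier transform of a measure of mass $O(1)$. Hence $\|F\|_\infty\le C(\log\lambda)\|f\|_\infty$.

On the support of $1-m_u$, put $\tau=\lambda^{-\epsilon}|\nabla P|\ge\rho$. Finite type gives $\lambda^{1-\epsilon}\le C\tau^D$. Thus $|\nabla^jP|\le C_j\tau^j$ for all $j\ge2$, and $|\partial_u^\beta m_u|\le C_\beta\tau^{|\beta|}$.

Each integration by parts therefore gains $\tau/|\nabla P|=\lambda^{-\epsilon}$. The multiplier of $\mathcal E_t$ and its $t$-derivative are $O(\lambda^{-N})$ for every $N$. By Sobolev embedding in $t$ and interpolation with $L^\infty$, the operator $\sup_{1\le t\le2}|\mathcal E_tf|$ is negligible on $L^p$ for $2\le p<\infty$.

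Lemma 5.1 and Plancherel's theorem give $\|F\|_2\le C_\epsilon\lambda^{-a/2+C\epsilon}\|f\|_2$. Interpolate with $L^\infty$ and apply Theorem 1. Since $-a/p_*=1/p_*-a$, we obtain
$$\|M_\mu^{\rm loc}f\|_p\le C_\epsilon\lambda^{1/p-a+C\epsilon}\|f\|_p\tag{5.1}$$
for $p=p_*$.

Lemma 5.1 also bounds the multiplier of the main term by $C_\epsilon\lambda^{-a+C\epsilon}$, and its $t$-derivative by $C\lambda$ times this. So (5.1) holds for $p=2$ by Sobolev embedding, and hence for $2\le p\le p_*$. Lemma 3.1 proves the theorem for $1/a<p\le p_*$. Interpolation with $L^\infty$ gives the rest. ∎

**The complex moment curve.** Affine functions restrict to $(z,\dots,z^D)$ as $\operatorname{Re}h$, where $h$ is a polynomial of degree at most $D$. Rescale to the unit disc with $\sup|\operatorname{Re}h|=1$. We may assume $\sup|h'|\asymp1$.

The set $\{|h'|\le r^{D-1}\}$ lies in $D$ discs of radius $Cr$, in which the level curves of $\operatorname{Re}h$ have length $O(r)$. By the coarea formula, the part of $\{|\operatorname{Re}h|\le\theta\}$ where $|h'|\asymp r^{D-1}$ has area $O(\min(r^2,\theta r^{2-D}))$. Summing over dyadic $r$ gives $a=2/D$ for $D\ge3$.

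For generic $z_0$, the hyperplane corresponding to $\operatorname{Re}(z-z_0)^D$ misses the origin, and its $\delta$-neighbourhood has measure $\gtrsim\delta^{2/D}$. Testing on a parallel $\delta$-slab shows that $p\ge D/2$ is necessary.

## 6. Fourier decay alone is not enough

**Proposition 6.1.** *For every $0<\alpha<1/2$ and $d\ge1$ there is a compactly supported positive measure with $|\hat\mu(\xi)|\lesssim|\xi|^{-\alpha}$ such that $M_\mu^{\rm loc}$ is unbounded on $L^p(\mathbb R^d)$ for every $p<\infty$.*

*Proof.* Taking a product with a smooth bump reduces matters to $d=1$. We construct positive measures $\mu_m$ on $[0,1]$ with
$$|\hat\mu_m(\xi)|\le C(1+|\xi|)^{-\alpha},\qquad\|M^{\rm loc}_{\mu_m}\|_{p\to p}\ge cm^{1/p}.$$
Then $\sum_k2^{-k}\mu_{2^{k^2}}$ has the required properties.

Write $\|u\|={\rm dist}(u,\mathbb Z)$, and put $b_i=e^{i/m^2}$ for $1\le i\le m$. Let $\Theta$ be a Fejér kernel on $\mathbb R/\mathbb Z$ with at least half its mass in $\{\|u\|\le1/(4m)\}$. Put
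$$d\mu_m=\mathbf 1_\Omega(y)\prod_{i=1}^m\Theta(\lambda\log(y+b_i))\,dy.$$

Expanding the product produces the constant 1 and finitely many oscillating terms with phases $\lambda\varphi$, where $\varphi''\not\equiv0$. Let $\Omega$ be $[0,1]$ with short intervals around the zeros of these $\varphi''$ removed. If the intervals are short enough, then $|\Omega|\ge1/2$ and $|\hat{\mathbf 1}_\Omega(\xi)|\le C(1+|\xi|)^{-1/2}$, uniformly in $m$.

By van der Corput's lemma, the oscillating terms contribute $O_m(\max(\lambda,|\xi|)^{-1/2})$. So the Fourier bound holds for large $\lambda$.

Take a large integer $\lambda\equiv m\pmod{m^2}$. By Weyl's criterion, each set $\{y:\|\lambda\log(y+b_i)\|\le1/(4m)\}$ has $\mu_m$-measure at least $1/8$. The set
$$E=\{z\in[1,8]:\|\lambda\log z\|\le1/(2m)\}$$
has measure $O(1/m)$.

If $t\in[1,2]$, $\|\lambda\log t\|\le1/(4m)$ and $x=tb_i$, then $x+ty=t(y+b_i)$, so $M^{\rm loc}_{\mu_m}\mathbf 1_E(x)\ge1/8$. For different $i$ these sets of $x$ are disjoint, and each has measure at least $c/m$. ∎
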